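\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand\CA{{\mathcal A}}
\newcommand\CD{{\mathcal D}}
\newcommand\CN{{\mathcal N}}
\newcommand\CO{{\mathcal O}}
\newcommand\CS{{\mathcal S}}
\newcommand\CZ{{\mathcal Z}}
\newcommand\bC{{\mathbb C}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fl{{\mathfrak l}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fq{{\mathfrak q}}
\newcommand\ft{{\mathfrak t}}
\newcommand\fu{{\mathfrak u}}
\newcommand\fz{{\mathfrak z}}
\newcommand\la{{\lambda}}
\newcommand\ga{{\gamma}}
\newcommand\ep{{\epsilon}}
\newcommand\wti{\widetilde}
\newcommand\ovr{\overline}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\Ind}{Ind}
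\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Restriction of unipotent representations of complex groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Notation and preliminary results}

The geometry in this section follows the cross-section method of
Guillemin, Sternberg and Knop, as developed in \cite{L1}. The
quantizations are those of \cite{BK1}, \cite{L2} and \cite{LMM}. The
goal is Theorem \ref{main}. It says that the restriction of a unipotent
representation of a complex group to any reductive subgroup contains
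only the representations which the orbit method predicts.

\medskip
Let $G$ be a simply connected complex semisimple group, and let
$H\subset G$ be a connected reductive algebraic subgroup. Fix maximal
tori $T\subset T_G$, with Weyl groups $W$ and $W_G$. Write $\ft_\bR$ for
the real span of the cocharacters of $T$. The Killing form of $\fg$
identifies reductive subalgebras with their duals, and gives the norms
used below. The center of $U(\fh)$ is $\CZ=\bC[\ft^*]^W$. The structure
sheaf of a variety is written $\CS$.

Harish-Chandra modules of a complex group are regarded as bimodules over
its enveloping algebra. Let $\fh=\ovr\fn+\fl+\fn$ be the decomposition
given by a parabolic subgroup. Normalized parabolic induction is written
$\Ind$. It is exact, and it is right adjoint to
$M\mapsto M/(\ovr\fn M+M\fn)$, where both actions of $\fl$ on the
quotient are shifted by $\rho_\fn$.

Let $\wti\CO$ be a connected finite cover of a nilpotent orbit
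$\CO\subset\fg^*$ of dimension $2n$. Let $R$ be its ring of regular
functions, and $X=\Spec R$. We use the following known results.

\begin{enumerate}
\item[(Q1)] $X$ is normal, Gorenstein, has rational singularities, and
is finite over $\ovr\CO$. The ring $R$ is positively graded, with $\fg$
in degree $2$. Let $Y^+\to X$ be a $\bQ$-factorial terminalization, and
$Y$ its smooth locus. The symplectic variety $Y$ has a
$G\times\bC^*$-equivariant formal quantization $\CD$ of period zero,
with a quantum comoment map $\Phi$. Here $\hbar$ has degree $2$. Setting
$\hbar=1$ in the span of the homogeneous sections gives the {\it
canonical quantization} $A$, and $\gr A=R$. See \cite{LMM}.

\item[(Q2)] The kernel $I$ of $U(\fg)\to A$ is a maximal ideal with
associated variety $\ovr\CO$. Its infinitesimal character $\la$ is
rational. See \cite{LMM}, \cite{MM}.

\item[(Q3)] The Harish-Chandra bimodules killed on both sides by $I$
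form a semisimple category. Its simple objects are the {\it unipotent
representations attached to} $\wti\CO$. They all occur in $A$ once
$\wti\CO$ is replaced by the largest cover with the same ideal
\cite{LMM}. They are unitary \cite{DM}. As $\wti\CO$ varies they include
the special unipotent representations of \cite{BV}.

\item[(Q4)] If $\wti\CO$ is {\it birationally rigid}, the singular locus
of $X$ has codimension at least $4$, and every equivariant line bundle
on $\wti\CO$ has finite order. In general there are a parabolic
subalgebra $\fq\subset\fg$ with Levi component $\fm$, and a birationally
rigid cover of an orbit $\CO_\fm$ of $[\fm,\fm]$ with canonical
quantization $A_\fm$, such that $\CO$ is induced from $\CO_\fm$ and $I$
kills $U(\fg)\otimes_{U(\fq)}(A_\fm\otimes\bC_{-\rho_\fq})$. In
particular $A$ and $A_\fm$ have the same infinitesimal character. See
\cite{LMM}.

\item[(Q5)] The period of a formal quantization of a smooth symplectic
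variety lies in $[\omega]+\hbar H^2_{DR}[[\hbar]]$. It is compatible
with products and with \'etale pullback. If $H^1(\CS)=H^2(\CS)=0$, each
such series is the period of exactly one quantization \cite{BK1}. A
graded quantization is {\it even} if it has a graded antiautomorphism
$\iota$ with $\iota(\hbar)=-\hbar$ and $\iota\equiv1$ modulo $\hbar$.
Even quantizations have period zero, and $\CD$ is even
\cite[\S2.3]{L2}.
\end{enumerate}
Since $\fg$ is semisimple, $\iota$ fixes $\Phi$. It follows that
$-\la\in W_G\la$.

\medskip
Let $\mu$ be the moment map to $\fh^*$, and let $y\in\wti\CO$ be a
general point. Write $e$ for the nilpotent part of $\mu(y)$, and $L$ for
the centralizer in $H$ of its semisimple part. We may assume that
$T\subset L$. Let $L'=[L,L]$, let $\fz$ be the center of $\fl$, and let
$\fz_0\subset\fz$ be the stabilizer of $y$. Put
\begin{equation}\label{datum}
\fa^*=(\fz/\fz_0)^*,\qquad \CO'=L'\cdot e,\qquad \wti\CO'=L'\cdot y .
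\end{equation}
The subspace $\fa^*\subset\ft^*$ is defined over $\bQ$.

Let $\fl^*_{pr}$ be the set of $\eta\in\fl^*$ such that $\ad\eta$ is
invertible on $\fh/\fl$. Let $X_L$, $Y_L^+$ and $Y_L$ be the components
through $y$ of $\mu^{-1}(\fl^*_{pr})$ in $X$, $Y^+$ and $Y$. The map
$H\times_L\fl^*_{pr}\to\fh^*$ is \'etale, and so are its base changes to
these three varieties. Thus $X_L$ is affine with rational Gorenstein
singularities, $Y^+_L$ is a projective crepant terminal model of $X_L$,
and $H\cdot Y_L$ is dense in $Y$. The variety $Y_L$ is symplectic, and
$\mu$ is a moment map for its $L$-action \cite{L1}. By the choice of
$L$, the projection $\mu'$ of $\mu|_{Y_L}$ to $\fl'^*$ has nilpotent
values.

\begin{proposition}\label{product}
The map $\wti\CO'\to\CO'$ is a finite cover, and $\mu(\wti\CO)$ has the
same closure as $H\cdot(\fa^*+\CO')$. Let $X'=\Spec\bC[\wti\CO']$. Remove
from $X'$ the orbits of codimension at least $4$, and let $F$ be the
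minimal resolution of what remains. Then there are a smooth affine
symplectic variety $B$ and an \'etale symplectic $L'$-map
$F\times B\to Y_L$.
\end{proposition}

\begin{proof}
The rank of a moment map at a point is the dimension of the orbit
through that point. For $L'$ this gives $\dim\wti\CO'=\dim\CO'$. The
algebra $\fz_0$ acts trivially on $Y_L$, so its Hamiltonians are
constant. They have degree $2$, so they vanish. Hence the moment map of
$\fz$ is a dominant map to $\fa^*$. This proves the first sentence.

Let $B$ be a small affine neighborhood of $y$ in $\mu'^{-1}(e)$. The
stabilizer in $L'$ is constant on $B$, and $B$ is orthogonal to the
orbits. So $\wti\CO'\times B\to Y_L$ is \'etale and symplectic for a
product form $\omega'+\omega_B$. Since $X_L$ is affine, we obtain
$\psi:X'\times B\to X_L$. Reflexive differential forms have functorial
pullbacks under morphisms of klt varieties \cite{Ke}. The pullback of
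$\omega$ to $\{0\}\times B$ is therefore $\omega_B$, which is
nondegenerate. Hence $\psi(\{0\}\times B)$ has the same dimension as
$B$. It consists of fixed points of $L'$, so
$\dim X_L/\!/L'\ge\dim B$.

A general fiber of $X_L\to X_L/\!/L'$ is irreducible and normal. By the
dimension count it contains $\wti\CO'$ as a dense orbit. Its ring of
functions lies between $\bC[\ovr{\CO'}]$ and $\bC[X']$, so the fiber is
$X'$. After shrinking $B$, the map $B\to X_L/\!/L'$ is \'etale and
$\psi$ is its base change. In particular $\psi$ is \'etale.

Pull back $Y_L^+$ by $\psi$, and discard the part over the orbits of
codimension at least $4$. The result is a projective crepant terminal
model of a variety with transversal Kleinian singularities. The only
such model is the minimal resolution $F\times B$, since each exceptional
curve of the latter sweeps out a divisor.
\end{proof}

Let $I'\subset U(\fl')$ and $\la'$ be attached to $\wti\CO'$ by (Q2).
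Note that $\la'$ is orthogonal to $\fa^*$. Choose a parabolic subgroup
$LN$ of $H$.

\begin{proposition}\label{embed}
There is an embedding of $U(\fh)$-bimodules
\[
A\hookrightarrow\bigoplus_\chi\Ind D_\chi ,
\]
where $\chi$ runs over a lattice of rational points of $\fa^*$. Each
$D_\chi$ is a union of Harish-Chandra bimodules for $L$, it is killed on
both sides by $I'$ and by $\fz_0$, and $\ad\fz$ acts on it by $\chi$.
The kernel of $\CZ\to A$ consists of the functions which vanish on
$\la'+\fa^*$.
\end{proposition}

\begin{proof}
The open subset $N\cdot Y_L$ of $\mu^{-1}(\fn^\perp)$ is isomorphic to
$N\times Y_L$. The Hamiltonians of $\ovr\fn$ cut out $Y_L$ in it
transversally. Restrict $\CN=\CD/\CD\Phi(\fn)$ to this open set, and
push it forward to $Y_L$. The Hamiltonian reduction $\CD_L=\CN^N$ is a
graded quantization of $Y_L$, with comoment map
$\Phi_L=\Phi+\hbar\rho_\fn$ on $\fl$. The natural map
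\begin{equation}\label{twosided}
\CD_L\longrightarrow\CN/\Phi(\ovr\fn)\CN
\end{equation}
is an isomorphism. Indeed both sides are flat and complete over
$\bC[[\hbar]]$, and the map is an isomorphism modulo $\hbar$.

We claim that $\CD_L$ is even. It acts on $\CN$ on the right, as the
full sheaf of endomorphisms. The Koszul resolution gives
\[
{\mathcal E}xt^{\dim\fn}_\CD(\CN,\CD)\cong\CD/\Phi(\fn)\CD .
\]
For $x\in\fl$, this duality turns right multiplication by $\Phi(x)$ into
left multiplication by $\Phi(x)-2\hbar\rho_\fn(x)$. Applying $\iota$
brings us back to $\CN$. We get a graded antiautomorphism $\iota_L$ of
$\CD_L$ which is the identity modulo $\hbar$, sends $\hbar$ to $-\hbar$,
and sends $\Phi(x)$ to $\Phi(x)+2\hbar\rho_\fn(x)$. This proves the
claim, and shows that $\iota_L$ fixes $\Phi_L$. For $x\in\fz_0$ the
section $\Phi_L(x)$ is central of degree $2$, so it is a multiple of
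$\hbar$. Being fixed by $\iota_L$, it is zero.

Next pull $\CD_L$ back to $F\times B$. Its period is zero. Since $X'$ is
Cohen--Macaulay with rational singularities, $H^i(F\times B,\CS)=0$ for
$i=1,2$. By (Q5) the pullback is the product of the canonical
quantization of $F$ with a quantization of $B$. Thus we have two
comoment maps for $\fl'$ into the same algebra, and they agree modulo
$\hbar$. If they agree modulo $\hbar^j$, the next term of their
difference is a $1$-cocycle of $\fl'$ in $\bC[X'\times B]$. By
Whitehead's lemma it is removed by an automorphism
$\exp(\hbar^{j-1}\ad f)$. So the two maps are conjugate, and $\Phi_L$
kills the Rees ideal of $I'$.

Take homogeneous sections in (\ref{twosided}) and set $\hbar=1$. This
gives a map of $\fl$-bimodules from $A/(\ovr\fn A+A\fn)$ to an algebra in
which $I'$ and $\fz_0$ map to zero. Let $D=\bigoplus D_\chi$ be its
image, decomposed under $\ad\fz$. On symbols the map is restriction to
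$Y_L$. The kernel of the adjoint map $A\to\Ind D$ is $H$-stable. Its
symbols therefore vanish on $H\cdot Y_L$, and the kernel is zero.

For the same reason $A^H\to D$ is injective. By the Harish-Chandra
homomorphism, the image of $z\in\CZ$ is $\Phi_L(z|_{\la'+\fa^*})$, where
the restriction is viewed in $S(\fz/\fz_0)$. Finally $\Phi_L$ is
injective on $S(\fz/\fz_0)$, because $Y_L\to\fa^*$ is dominant.
\end{proof}

Consider the irreducible representations of a Levi subgroup which have
unitary central character and are unipotent on the derived group. Call
the irreducible summands of the representations induced from them {\it
geometric}. These are the representations which the orbit method
attaches to covers of coadjoint orbits. Kirillov's restriction and
induction rules for nilpotent groups \cite{Ki} suggest the following.

\begin{conjecture}
Restriction to a connected complex reductive subgroup, and unitary
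induction from such a subgroup, take geometric representations to direct
integrals of geometric representations.
\end{conjecture}

The main result is the first assertion for all unipotent
representations, in a sharp form. Its proof occupies Sections
\ref{modular} and \ref{complex}.

\begin{theorem}\label{main}
Let $\pi$ be any unipotent representation of $G$, and choose $\wti\CO$
so that $\pi$ occurs in $A$. Let $H\subset G$ be any connected reductive
subgroup, and define $L$, $\fa^*$, $\wti\CO'$ by (\ref{datum}). Then
almost every irreducible representation in the direct integral
decomposition of $\pi|_H$ is a summand of a unitarily induced
representation
\[
\Ind_{LN}^H\sigma .
\]
Here $\sigma|_{L'}$ is a unipotent representation attached to
$\wti\CO'$, and the central character of $\sigma$ is unitary and trivial
on $\exp\fz_0$.
\end{theorem}

Thus a single Levi subgroup and a single nilpotent cover govern the
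whole spectrum, and both are read off from a general point of the image
of the moment map. No complementary series for $L$ are needed, and
nothing is needed from the smaller orbits in that image. Taking for $H$
the diagonal in a product gives the following.

\begin{corollary}
Let $\pi_1,\dots,\pi_m$ be unipotent representations of $G$, attached to
covers of $\CO_1,\dots,\CO_m$. Let $s+e$ be the Jordan decomposition of
a general element of $\CO_1+\dots+\CO_m$. Then
$\pi_1\otimes\dots\otimes\pi_m$ is a direct integral of geometric
representations. They all come from the Levi subgroup $Z_G(s)$ and from
one cover of the orbit $Z_G(s)\cdot e$.
\end{corollary}

Barbasch \cite{B} conjectured that every nilpotent orbit carries unitary
representations whose restrictions to the maximal compact subgroup are
given by regular functions on its covers, and treated a large class of
classical orbits. Such representations are now available for all orbits
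by \cite{LMM}, \cite{MM} and \cite{DM}. Theorem \ref{main} concerns
their restrictions to noncompact subgroups. The earlier decompositions
that I know treat particular representations and subgroups, such as dual
pairs in the stable range \cite{Li} and tensor products of small
representations \cite{DS}. Clozel \cite{C} predicted that restriction
and induction take an unramified Arthur type to a single Arthur type,
and Venkatesh \cite{V} proved this for $p$-adic general linear groups.
Theorem \ref{main} is a statement of that kind for all complex groups
and all $K$-types, with nilpotent covers in the place of Arthur's
$SL(2)$. That the support of $\CZ$ is an affine subspace modulo $W$, as
in Proposition \ref{embed}, is shown in greater generality by Kitagawa
\cite{Kit}. See also \cite{L3}. The theorem does not determine the
multiplicities or the spectral measure, and it does not assert that
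every $\sigma$ occurs.

\section{The modular case}\label{modular}

For a real weight $\ga$ put $\ga^+(x)=\max_w(w\ga)(x)$. The maximum is
over $W_G$ for weights of $G$, and over $W$ for weights of $H$. This
section proves the following inequality by reduction to characteristic
$p$.

\begin{theorem}\label{ineq}
For all $x\in\ft_\bR$,
\[
\rho_G^+(x)-\la^+(x)\ \ge\ \rho_H^+(x)-\la'^+(x).
\]
\end{theorem}

All our data are defined over a finitely generated subring of $\bC$. We
specialize them to an algebraically closed field $k$ of large
characteristic $p$, and indicate this by a subscript. For large $p$ the
geometric properties of $X$ used below persist. By generic freeness we
may also assume that any given finite list of finitely generated modules
specializes flatly. Constants $C$ do not depend on $p$.

Take $\la$ dominant, write $\rho=\rho_G$, and let $\fu\subset\fg$ be the
span of the positive root vectors. Fix a regular dominant cocharacter
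$x$ of $T_G$, and grade modules by the weights of $x$. Call a finitely
generated graded module over $R$ or $R_k$ {\it attracted} if $\fu$ acts
on it nilpotently. Such a module is finite over the symmetric algebra of
the negative root vectors. A nilpotent orbit meets $\fu$ in half its
dimension \cite{S}, so an attracted module $M$ has dimension at most
$n$. Define $a(M)$ and $b(M)$ by
\[
\ch M=\sum_j\dim M_j\,e^{j\ep}
=a(M)\ep^{-n}+b(M)\ep^{1-n}+O(\ep^{2-n}),\qquad\ep\to0^+ .
\]
These numbers are additive. They vanish if $\dim M\le n-2$, and
$b(M)\ge0$ if $a(M)=0$. Raising all degrees by $c$ adds $c\,a(M)$ to
$b(M)$. We use the same notation for any graded space with such an
expansion.

\begin{lemma}\label{lower}
There is $C$ such that $b(M)\ge-C\,a(M)$ for every attracted quotient
$M$ of $R_k$.
\end{lemma}

\begin{proof}
Filter $M$ using the monomials in $\fu$. The successive quotients are
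quotients of $R_k/\fu R_k$ with their degrees raised. So we may assume
that $\fu M=0$. In characteristic zero choose a graded Noether
normalization $S$ of $R/\fu R$, and homogeneous generators over $S$.
Some of these generators span a free $S_k$-submodule $M'\subset M$ with
$\dim M/M'<n$. Then $a(M)=a(M')$ and $b(M)\ge b(M')$, and there are only
finitely many possibilities for $\ch M'$.
\end{proof}

\begin{lemma}\label{det}
Assume that $\wti\CO$ is birationally rigid. Let $E$ be a finitely
generated $G$-equivariant $R$-module of rank $r$, and let $M$ be
attracted. Then
\[
\sum_i(-1)^i(a,b)\big(\Tor_i^R(E,M)\big)=r\cdot(a,b)(M).
\]
The same holds over the ring $R_k^p$ of $p$-th powers, for modules $M$
on which the $p$-th powers of $\fu$ act nilpotently.
\end{lemma}

\begin{proof}
By (Q4) and \cite{S}, the singular locus of $X$ meets the support of $M$
in dimension at most $n-2$. So the terms with $i>2n$ vanish, and both
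sides are additive in $M$. We may assume that $M$ is a graded domain.
There is nothing to prove if $\dim M\le n-2$. If $\dim M=n-1$, only the
ranks at its generic point matter, and $X$ is smooth there.

If $\dim M=n$, we may now replace $M$ by its normalization. For a graded
$M$-module $M'$ of rank $m$ we have $a(M')=m\,a(M)$. Comparison with a
free graded submodule shows that $b(M')-m\,b(M)$ is an additive function
of $\det M'$ in the graded class group of $M$. Outside codimension $2$,
the alternating product of the determinants of the $\Tor_i^R(E,M)$ is
the pullback of $\det E$. By (Q4), a power of $\det E$ has an invariant
trivialization on $\wti\CO$, and hence on the smooth locus of $X$. So
this class is torsion and contributes nothing. The proof for $R^p_k$ is
the same.
\end{proof}

Write $\Delta(\ga)$ for the Verma module with infinitesimal character
$\ga$ and highest weight $\ga-\rho$. Put
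$M_\la=A\otimes_{U(\fg)}\Delta(\la)$. It is a cyclic $A$-module. It is
nonzero, because $U(\fg)/I$ is a summand of $A$ and $\la$ is dominant.
As a $\fg$-module it has finite length, and its composition factors are
highest weight modules with annihilator $I$. They have Gelfand--Kirillov
dimension $n$ by Joseph's theorem \cite[Kap.~10]{J}. For the filtration
given by the generator, $\gr M_\la$ is $R/J$ with its degrees raised by
$(\la-\rho)(x)$. The ideal $J$ contains $\fu$, and $a(R/J)>0$.

\begin{lemma}\label{slope}
If $\wti\CO$ is birationally rigid, then
$b(R/J)=(\rho-\la)(x)\,a(R/J)$.
\end{lemma}

\begin{proof}
We must show that $s=b(M_\la)/a(M_\la)$ is zero. Let $W_\la\subset W_G$
be the stabilizer of $\la$. There are rational numbers $c_w$, constant
on the cosets $wW_\la$, such that $\ch M_\la=\Theta(\la)$, where
\[
\Theta(\eta)=\frac{\sum_{w\in W_G}c_w\,e^{\ep(w\eta)(x)}}
{\prod_{\alpha>0}2\sinh(\ep\alpha(x)/2)} .
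\]
Let $V$ be the irreducible finite dimensional module with a regular
highest weight $\kappa$. Let $E$ be the summand of $V\otimes A$ with
generalized left infinitesimal character $\la+\kappa$. Comparing norms,
a weight $\nu$ of $V$ satisfies $\la+\nu\in W_G(\la+\kappa)$ exactly
when $\nu\in W_\la\kappa$. So
\[
\ch(E\otimes_AM_\la)=|W_\la|\,\Theta(\la+\kappa).
\]
The right $A$-module $E$ is projective. Choose a $G$-stable good
filtration on it. There is a spectral sequence from
$\Tor^R(\gr E,\gr M_\la)$ to $E\otimes_AM_\la$. By Lemma \ref{det},
$\Theta(\la+\kappa)$ has a pole of order at most $n$, and satisfies
$b=sa$.

The points $\la+\kappa$ are Zariski dense, so these two statements hold
for every $\Theta(\eta)$. The denominator of $\Theta$ is
$\ep^{\dim\fu}$ times an even power series. Therefore $a$ and $b$ are
homogeneous polynomials in $\eta$, of degrees $\dim\fu-n$ and
$\dim\fu-n+1$. Since $a\ne0$, the identity $b=sa$ forces $s=0$.
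\end{proof}

The next lemma says that $A_k$ is Frobenius-constant in the sense of
\cite{BK2}. The grading in it is that of (Q1).

\begin{lemma}\label{center}
For any cover, $A_k$ has a central subalgebra $Z$ with a
$G_k$-equivariant isomorphism $R_k^p\cong Z$. The image of a homogeneous
element $f^p$ has symbol $f^p$, and the image of $v^p$ is $v^p-v^{[p]}$
for $v\in\fg_k$. The $Z$-module $A_k$ is finite, and is locally free on
the smooth locus.
\end{lemma}

\begin{proof}
Let $Z_0\subset A_k$ be the image of the $p$-center of $U(\fg_k)$. It is
a domain over which $A_k$ is finite. The $G_k$-invariants of the
$p$-center without constant term map to scalars. These scalars vanish,
as one sees on the generator of $M_{\la,k}$. So $\Spec Z_0$ is the
closure of a nilpotent orbit of dimension $2n$, and its ideal is
homogeneous. Taking symbols shows that this orbit is the Frobenius twist
$\CO^{(1)}$ of $\CO_k$.

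Let $\CA$ be the Rees algebra of $A_k$. Each $\CA/\hbar^j$ defines a
sheaf of algebras on $\CO^{(1)}$, and $R_k^p\subset\CA/\hbar$ defines a
finite \'etale algebra there. \'Etale locally, this algebra is spanned
by idempotents. Let $\varepsilon$ lift one of them to $\CA/\hbar^j$.
Then $\varepsilon(\CA/\hbar^j)(1-\varepsilon)$ is zero modulo $\hbar$,
so it is zero, and likewise with the factors reversed. Thus the lifts
are central and unique, and they descend. Since $R_k$ is the ring of
functions on $\wti\CO_k$, the global sections of $\CA/\hbar^j$ on
$\CO^{(1)}$ are $\CA/\hbar^j$ itself. We obtain compatible homomorphisms
$R_k^p\to\CA/\hbar^j$. By uniqueness they are graded and equivariant, so
they come from a homomorphism to $\CA$. Now set $\hbar=1$. The module
$A_k$ is maximal Cohen--Macaulay over $Z$, because $R_k$ is so over
$R^p_k$. This gives the last assertion.
\end{proof}

Let $\ovr U$ be the image of $U(\fg_k)$ in $A_k$, and let $Z_+$ be the
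ideal of the vertex in $Z$. For a finite dimensional rational module
$V$, let $\wid_xV$ be the difference between the largest and the
smallest value of its weights at $x$. Let $St$ be the Steinberg module,
with highest weight $(p-1)\rho$. It is the only restricted simple
$\fg_k$-module with its infinitesimal character. Write $\pr$ for the
projection onto the corresponding generalized eigenspace of
$U(\fg_k)^{G_k}$.

\begin{proposition}\label{width}
For any cover there is $C$ such that every restricted simple
$\ovr U$-module $L(\kappa)$ satisfies
\[
\wid_xL(\kappa)\le2p(\rho-\la)(x)+C .
\]
\end{proposition}

\begin{proof}
Let $V$ be the Weyl module with highest weight $(p-1)\rho-\kappa$. Then
$\pr(V\otimes L(\kappa))\ne0$, so $\pr(V\otimes\ovr U)\ne0$. The widths
of $V$ and $L(\kappa)$ add up to $2(p-1)\rho(x)$. It is therefore enough
to prove, for every finite dimensional $G_k$-module $V$, that
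\begin{equation}\label{claim}
\pr(V\otimes A_k)\ne0\quad\Longrightarrow\quad
\wid_xV\ge2p\la(x)-C .
\end{equation}

Suppose first that $\wti\CO$ is birationally rigid. Let
$E=\pr(V\otimes A_k)$, and let $J^{(p)}\subset Z$ be the ideal of $p$-th
powers of elements of $J_k$. Put $M=E/EJ^{(p)}$. This is a graded left
$\fg_k$-module and a right $A_k$-module. The $Z$-module $E$ is
equivariant, has positive rank, and is locally free on the smooth locus.
The degrees in $Z/J^{(p)}$ are $p$ times those in $R_k/J_k$. Lemmas
\ref{det} and \ref{slope} give $a(M)>0$ and
\[
b(M)/a(M)=p(\rho-\la)(x).
\]
All composition factors of the $\fg_k$-module $M/MZ_+^j$ are copies of
$St$ with shifted gradings. In each degree this quotient equals $M$ when
$j$ is large. Choose an element of weight zero in $U(\fg_k)$ which acts
on $St$ as the projection onto the lowest weight line. Let $M'$ be its
generalized $1$-eigenspace in $M$. Then $M'$ is a direct summand of the
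right $A_k$-module $M$, and
\[
\ch M=\ch M'\cdot e^{(p-1)\rho(x)\ep}\ch St .
\]
Since $\ch St$ is even in $\ep$, we get
$b(M')/a(M')=\rho(x)-p\la(x)$.

On the other hand $M'$ is a graded quotient of $V\otimes A_k$. So it has
a filtration by cyclic right modules whose generators are images of
weight vectors of $V$. The associated graded of each is an attracted
quotient of $R_k$, shifted by the degree of its generator. If $m$ is the
smallest degree in $V$, Lemma \ref{lower} gives $b(M')/a(M')\ge m-C$.
Thus $-m\ge p\la(x)-C$, with a new $C$. Apply this also to $-w_0x$, and
use $-w_0\la=\la$. The same lower bound then holds for the largest
degree in $V$, and (\ref{claim}) follows.

In general take $\fq$ and $\fm$ as in (Q4), and put
\[
Q=U(\fg_k)\otimes_{U(\fq_k)}(A_{\fm,k}\otimes k_{-\rho_\fq}).
\]
The projection $\pr$ is given by a nonzero invariant idempotent in
$\operatorname{End}V\otimes\ovr U$. If $\pr(V\otimes Q)$ were zero, its
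matrix entries would generate a nonzero $G_k$-stable ideal of $\ovr U$
killing $Q$. As $\ovr U$ is a domain finite over $Z_0$, this ideal would
meet $Z_0$ in a nonzero $G_k$-stable ideal. The support of $Q$ over
$Z_0$ would then miss $\CO^{(1)}$. But that support is the Frobenius
twist of $\ovr\CO_\fm+\fq^\perp$, which meets the induced orbit. So
$\pr(V\otimes Q)\ne0$.

The module $V\otimes Q$ is filtered by modules induced from
$V'\otimes A_{\fm,k}$, where $V'$ runs over the composition factors of
$V$ for the parabolic subgroup. The infinitesimal character of $St$ is
$0$ modulo $p$, and is fixed by $W_G$. So some $V'\otimes A_{\fm,k}$ has
a nonzero Steinberg component for $[\fm,\fm]$. Let $\la_\fm$ be the
infinitesimal character of $A_\fm$. Choose $x'\in W_Gx$ with
$\la_\fm(x')=\la(x)$. By the birationally rigid case for $[\fm,\fm]$,
\[
\wid_xV=\wid_{x'}V\ge\wid_{x'}V'\ge2p\la(x)-C. \qedhere
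\]
\end{proof}

\begin{lemma}\label{over}
Let $U_1$ be the image of $U(\fh_k)$ in $A_k$. Every restricted simple
$U_1$-module is a composition factor of the restriction of a restricted
simple $\ovr U$-module.
\end{lemma}

\begin{proof}
Let $Z_1\subset Z$ be the image of the $p$-center of $U(\fh_k)$, and let
$Z_2$ be its integral closure in $Z$. These rings are positively graded,
and $Z_2$ is finite over $Z_1$. So their completions at the vertex are
domains
\[
\hat Z_1\subset\hat Z_2=Z_2\otimes_{Z_1}\hat Z_1\subset\hat Z .
\]
The given simple module corresponds to a primitive idempotent
$\varepsilon$ of $U_1\otimes_{Z_1}\hat Z_1$.

Let $K_2$, $K$ and $\hat K$ be the fraction fields of $Z_2$, $Z$ and
$\hat Z$. Since $Z$ is normal, $K_2$ is algebraically closed in $K$. The
ring $D=U_1Z_2\otimes_{Z_2}K_2$ is a division algebra of finite
dimension over $K_2$. By flatness of completion and absence of torsion,
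$U_1\otimes_{Z_1}\hat Z_1$ embeds in $D\otimes_{K_2}\hat K$. The center
of $D\otimes_{K_2}K$ is a local Artinian ring, so every proper ideal of
$D\otimes_{K_2}K$ is nilpotent. In particular the kernel of
$D\otimes_{K_2}K\to A_k\otimes_ZK$ is nilpotent, and this remains true
over $\hat K$.

Hence $\varepsilon$ has nonzero image in $A_k\otimes_Z\hat Z$. By
Nakayama's lemma it has nonzero image in $A_k/Z_+A_k$. The latter is a
finite dimensional restricted $\ovr U$-module, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
By Proposition \ref{embed}, the image of $\CZ$ in $A$ is the ring of
functions on the image of $\la'+\fa^*$ in $\ft^*/W$. The algebra $A^H$
is generically free over this ring, because $\gr A^H=R^H$ is commutative
and finitely generated. Let $\ga$ be the dominant conjugate of a general
rational point of $\la'+\fa^*$, and let $\CZ_\ga$ be its maximal ideal.
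Then $A^H\CZ_\ga\ne A^H$, so $A\CZ_\ga\ne A$. Tensoring with a dominant
Verma module is faithful on Harish-Chandra bimodules with that right
infinitesimal character, and on their unions \cite[Theorem 5.9]{BG}.
Therefore $A\otimes_{U(\fh)}\Delta_\fh(\ga)\ne0$.

Take $p$ large, with $(p-1)\ga$ a character of $T$. The last module
stays nonzero over $k$, and its generator is a highest weight vector for
$\fh_k$. So the restricted simple $\fh_k$-module with highest weight
$\ga-\rho_H$ modulo $p$ is a $U_1$-module. By Lemma \ref{over} it occurs
in a restricted simple $\ovr U$-module $L(\kappa)$. Let $V$ be the Weyl
module of $H_k$ with highest weight $(p-1)\ga$. Then
$V\otimes L(\kappa)$ has an $\fh_k$-composition factor with highest
weight $-\rho_H$ modulo $p$. This is the Steinberg module of $\fh_k$.
Hence, for all $x\in\ft_\bR$,
\[
2(p-1)\rho_H^+(x)\le(p-1)\big(\ga^+(x)+\ga^+(-x)\big)+\wid_xL(\kappa).
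\]
The weights $\kappa/p$ are bounded, so the functions
$p^{-1}\wid_xL(\kappa)$ of $x$ are equicontinuous. Proposition
\ref{width} therefore bounds their upper limit for every real $x$,
regular or not. Letting $p\to\infty$,
\[
2\rho_H^+(x)\le\ga^+(x)+\ga^+(-x)+2\rho_G^+(x)-2\la^+(x).
\]
Now let the rational point tend to $\la'$, and use $-\la'\in W\la'$.
\end{proof}

\section{The complex case}\label{complex}

We now prove Theorem \ref{main}. The inequality above controls the
spectrum of the spherical vector $1\in A$. The multiplication of $A$
then transfers this control to all other vectors.

By (Q3) the bimodule $A$ is unitary. Decompose its completion under $H$
as a direct integral of isotypic representations, indexed by the
irreducible unitary representations $\tau$. For almost all $\tau$ the
component map $u\mapsto u_\tau$ is a nonzero map of $U(\fh)$-bimodules
on $A$. Put $dm_u=\|u_\tau\|^2d\tau$.

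Write $\ga=\ga(\tau)$ for the left infinitesimal character of $\tau$.
The right one is $-\ovr\ga$. For $z\in\CZ$ put
$z^*(\ga)=\ovr{z(-\ovr\ga)}$. Then left multiplication by $z$ is adjoint
to right multiplication by $z^*$. On the support of $m_u$ the real part
of $\ga$ is bounded, because $u$ involves only finitely many types of
the maximal compact subgroup. Since $u$ is an analytic vector, there is
$\delta>0$ with
\begin{equation}\label{analytic}
\int e^{\delta|\ga|}\,dm_u<\infty .
\end{equation}
By Proposition \ref{embed}, almost every $\ga$ lies in
$\Sigma=W(\la'+\fa^*)$. For $\ga=w(\la'+\xi)$ with $\xi\in\fa^*$, put
\[
d(\ga)=|\re\xi|=\big(|\re\ga|^2-|\la'|^2\big)^{1/2}.
\]

\begin{lemma}\label{spherical}
We have $d(\ga)=0$ almost everywhere for $m_1$.
\end{lemma}

\begin{proof}
The argument is that of \cite{CHH}. The matrix coefficient of $1$ is a
multiple of the spherical function of $G$ with infinitesimal character
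$\la$. Up to factors of polynomial size, its value at $\exp x$ is
$e^{2(\la^+-\rho_G^+)(x)}$. The analogous estimate holds for the
spherical function $\phi>0$ of $H$ with infinitesimal character $\la'$.
By Theorem \ref{ineq} the first is at most $C(1+|x|)^C\phi(\exp x)$ for
$x\in\ft_\bR$.

Let $f$ be a continuous function on $H$ with compact support, and
biinvariant under the maximal compact subgroup. Integration against
$\phi$ is multiplicative for convolution, and $\phi(h^{-1})=\phi(h)$.
Applied to the $j$-th convolution power of $f^**f$, the estimate gives
\[
\int|\hat f(\tau)|^{2j}\,dm_1\le C_f(1+j)^C\Big(\int_H|f|\phi\Big)^{2j}.
\]
Let $j\to\infty$. On the support of $m_1$ we get
$|\hat f(\tau)|\le\int|f|\phi$ for all $f$. So the spherical function of
$\tau$ is bounded in absolute value by $\phi$. Multiplied by the Weyl
denominator, that spherical function is an exponential polynomial whose
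exponents are all the $2w\ga$. Hence $\re\ga(x)\le\la'^+(x)$ for all
$x$, and $|\re\ga|\le|\la'|$.
\end{proof}

Let $A_{\le r}$ be the intersection of $A$ with
$\bigoplus_{|\chi|\le r}\Ind D_\chi$, and define $A_{<r}$ in the same
way.

\begin{proposition}\label{half}
If $u\in A_{\le r}$, then $d(\ga)\le r/2$ almost everywhere for $m_u$.
\end{proposition}

\begin{proof}
Let $M=\CZ u\CZ$. On $\Ind D_\chi$ the algebra $\CZ\otimes\CZ$ acts
through its restriction to the set of pairs
\begin{equation}\label{graph}
(\la'+\xi+\chi,\ \la'+\xi),\qquad\xi\in\fa^* .
\end{equation}
So $M$ has finitely many generators $u_j$ over the right copy of $\CZ$.
Let $M_\ga=M/M\CZ_\ga$, with the quotient norm defined by these
generators. If $d(\ga)=0$, then (\ref{graph}) shows that the left
$\CZ$-module $M_\ga$ is supported at points $\ga'$ with
\begin{equation}\label{support}
\ga'\in\Sigma,\qquad d(\ga')\le r,\qquad|\ga'|\le|\ga|+r .
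\end{equation}

For $v\in M$, the functional $v'\mapsto\langle vv',u\rangle$ on $A$
vanishes on all but finitely many $G$-isotypic components. These are
finite dimensional, so the functional equals
$\langle v',v^\flat\rangle$ for some $v^\flat\in A$. Put
$\Lambda_\tau(v)=\langle1_\tau,v^\flat_\tau\rangle$. Since
$(vz)^\flat=v^\flat z^*$, the functional $\Lambda_\tau$ factors through
$M_{\ga(\tau)}$. Its norm there is at most
$\|1_\tau\|\sum_j\|(u_j^\flat)_\tau\|$. Also
$\langle v,u\rangle=\int\Lambda_\tau(v)\,d\tau$. Only spherical $\tau$
contribute to this integral, and for them $z^*(\ga)=\ovr{z(\ga)}$. So
for $f,f'\in\CZ$,
\begin{equation}\label{transfer}
\int f(\ga)\ovr{f'(\ga)}\,dm_u=\langle fuf'^*,u\rangle
=\int\Lambda_\tau(fu)\,\ovr{f'(\ga)}\,d\tau .
\end{equation}
By Lemma \ref{spherical}, the last integral involves only points with
$d(\ga)=0$.

Fix $\ga_0\in\Sigma$ with $d_0=d(\ga_0)>r/2$. We will show that $m_u$
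vanishes near $\ga_0$. Using the complex bilinear form on $\ft^*$, put
\[
g(\ga)=d_0+(\re\ga_0,\ga-\ga_0)/d_0 .
\]
Suppose that $\ga_0=w(\la'+\xi_0)$ and $\ga=w(\la'+\xi)$ with the same
$w$. Then
\[
\re g(\ga)=(\re\xi_0,\re\xi)/d_0\le d(\ga).
\]
Choose a polynomial $q$ with $q(\ga_0)=1$. Require that it vanish on the
components of $\Sigma$ which miss $\ga_0$, and at the other points of
$W\ga_0$. Then
\begin{equation}\label{tangent}
\ga\in\Sigma,\quad q(\ga)\ne0\quad\Longrightarrow\quad
\re g(\ga)\le d(\ga).
\end{equation}
Let $\wti M=\bC[\ft^*]\otimes_\CZ M$. Choose $l$ generators of it over
the right copy of $\CZ$, and use them to norm its fibers $\wti M_\ga$.
These fibers have dimension at most $l$. Let
$\Tr=\sum_ww:\bC[\ft^*]\to\CZ$, which also maps $\wti M$ to $M$. For
$s\in\bC$ define
\[
f_s(\ga)=\sum_{w\in W}q(w\ga)^le^{sg(w\ga)},\qquad
f_su=\Tr\big(e^{sg}q^l\otimes u\big)\in M_\ga .
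\]

The operators $g$ and $\Tr$, and the vector $q^l\otimes u$, are given by
polynomial matrices. So their norms at $\ga$ are at most polynomial in
$|\ga|$. The vector $q^l\otimes u$ lies in the sum of the generalized
eigenspaces of $\bC[\ft^*]$ on which $q\ne0$. Assume $d(\ga)=0$. By
(\ref{support}) and (\ref{tangent}), the eigenvalues of $g$ on that
subspace have real part at most $r$. Recall that an operator $P$ on a
Hilbert space of dimension at most $l$, with eigenvalues $\nu_i$,
satisfies
\[
\|e^P\|\le(1+2\|P\|)^l\max_ie^{\re\nu_i}
\]
(see \cite[Ch.~II, \S6]{GS}). For real $s\ge0$ and $d(\ga)=0$ we obtain
\begin{equation}\label{bounds}
\|f_su\|_{M_\ga}\le C(1+s)^C(1+|\ga|)^Ce^{rs},\qquad
|f_s(\ga)|\le C(1+|\ga|)^C .
\end{equation}

For $s$ in a bounded subset of $\bC$, the same estimates give the bound
\[
C(1+|\ga|)^Ce^{C|\im s||\ga|}
\]
for both quantities. This bound also holds for $f_s$ on the support of
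$m_u$. The constant in the exponent does not depend on the bounded set.
Put $f=f_s$ and $f'=f_{\bar s}$ in the two integrals of
(\ref{transfer}). By (\ref{analytic}) for $u$ and for $1$, they are
holomorphic in $s$ in a strip around the real axis. Their derivatives at
$s=0$ agree, by (\ref{transfer}) for polynomials. So they are equal, and
(\ref{bounds}) gives
\[
\int|f_s(\ga)|^2\,dm_u\le C(1+s)^Ce^{rs},\qquad s\ge0 .
\]
Choose $c$ with $r/2<c<d_0$. By Fubini's theorem, $m_u$-almost every
$\ga$ satisfies
\begin{equation}\label{finite}
\int_0^\infty e^{-2cs}|f_s(\ga)|^2\,ds<\infty .
\end{equation}

Now let $\ga$ be close to $\ga_0$. Each $q(w\ga)$ is close to $0$ or to
$1$, and $q(\ga)$ is close to $1$. So $f_s(\ga)$ is a finite exponential
sum in $s$, in which $e^{sg(\ga)}$ has a nonzero coefficient. Since
$\re g(\ga)>c$, the integral (\ref{finite}) diverges. Thus a
neighborhood of $\ga_0$ has measure zero.
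\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to treat $A$. The numbers $|\chi|$ form a discrete set, and
$A$ has countable dimension. So we may fix $\tau$ outside one null set,
such that $d(\ga(\tau))\le r/2$ whenever $A_{\le r}$ has a nonzero
$\tau$-component. Take the least such $r$. Then the bimodule of $\tau$
is a quotient of $A_{\le r}/A_{<r}$. Hence it is a subquotient of
$\Ind D_\chi$ for some $\chi$ with $|\chi|=r$.

It is then a subquotient of $\Ind D'$, for a finitely generated
$D'\subset D_\chi$. The isotypic components of $\Ind D'$ are finite over
$\CZ$. Apply the Artin--Rees lemma to one which meets $\tau$. It shows
that $\tau$ is a subquotient of $\Ind(D'/\CZ_\ga^jD')$ for large $j$.
The bimodule $D'/\CZ_\ga^jD'$ has finite length. So $\tau$ is a
subquotient of $\Ind\sigma$, for an irreducible subquotient $\sigma$ of
$D_\chi$.

The center $\fz$ acts on $\sigma$ on the left and on the right by
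characters $\xi_1,\xi_2\in\fa^*$, and $\xi_1-\xi_2=\chi$. The two
infinitesimal characters of $\tau$ are $\la'+\xi_1$ and $\la'+\xi_2$.
They are conjugate to $\ga$ and $-\ovr\ga$, so
\[
|\re\xi_1|\le|\chi|/2,\qquad|\re\xi_2|\le|\chi|/2,\qquad
\re\xi_1-\re\xi_2=\chi .
\]
This forces $\re\xi_1=\chi/2=-\re\xi_2$. Thus $\xi_1+\xi_2$ is
imaginary, which means that the central character of $\sigma$ is
unitary. The restriction of $\sigma$ to $L'$ is irreducible, and is
killed on both sides by $I'$. By (Q3) it is a unipotent representation
attached to $\wti\CO'$, and it is unitary. Therefore $\Ind\sigma$ is
unitary, and $\tau$ is one of its summands.
\end{proof}

\section{The real case}

Theorem \ref{ineq} involves only infinitesimal characters, so it also
applies to real groups. The following criterion is the counterpart, for
unipotent representations, of the geometric criterion of Benoist and
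Kobayashi \cite{BeK} for homogeneous spaces.

\begin{corollary}
Assume that $H$ is semisimple, and that the image of $\CO$ in $\fh^*$
contains a regular semisimple element. Let $H_\bR\subset G_\bR$ be
connected real semisimple groups with finite center, whose complexified
Lie algebras are $\fh\subset\fg$. Then every irreducible unitary
representation of $G_\bR$ with infinitesimal character $\la$ is tempered
on $H_\bR$.
\end{corollary}

\begin{proof}
Here $L=T$, so $\la'=0$. Choose compatible Cartan involutions. The
leading exponents of the representation are restrictions of weights
$w\la-\rho_G$. So at $\exp x$, for $x$ in a Cartan subspace of $H_\bR$,
the matrix coefficients of its Harish-Chandra module are at most
\[
C(1+|x|)^Ce^{(\la^+-\rho_G^+)(x)}
\]
(see \cite[Ch.~VIII]{Kn}). By Theorem \ref{ineq} this is at most
$C(1+|x|)^Ce^{-\rho_H^+(x)}$. The coefficients therefore lie in
$L^{2+\ep}(H_\bR)$ for all $\ep>0$, and the restriction is tempered by
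\cite{CHH}.
\end{proof}

\end{document}
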